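# A superpolynomial bound for the toral rank conjecture, and the conjecture in rank four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Halperin's toral rank conjecture predicts that a compact space with an almost free action of an $r$-torus has total rational Betti number at least $2^r$. The known general lower bounds are linear in $r$. We prove a general lower bound asymptotic to $e^{2\sqrt r}/(2r)$. We also prove the conjecture for tori of rank four, in cohomogeneity at most $7$, and in dimension at most $14$. No formality, simple connectivity or Poincaré duality is assumed.

## 1. Introduction

Let $\mathbb T=(S^1)^r$, $r\ge1$, act on a path-connected space $X$. Cohomology is singular, with rational coefficients. Call the action *admissible* if $H^*(X)$ and $H^*_{\mathbb T}(X)$ are finite-dimensional. By Hsiang's theorem, every almost free action on a compact Hausdorff space with finite-dimensional cohomology is admissible [AZ, Theorem 2.1]. Put
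$$\beta=\dim H^*(X),\qquad n=\max\{j: H^j(X)\neq0\}.$$
The toral rank conjecture asserts that $\beta\ge2^r$.

### Previous results

Allday and Puppe proved that $\beta\geq 2r$, and that $\beta\ge 2(r+1)$ for $r\ge3$. This gives the conjecture for $r\le3$ [AP, §4.4]. To my knowledge, the best general bound is Amann's [A]:
$$\beta\ge2\bigl(r+\lfloor r/3\rfloor\bigr).$$
For $r=4$ it gives $\beta\geq10$. Zoller [Z] obtained bounds that depend on $n$ and on the low Betti numbers.

Amann and Zoller [AZ, Theorem A], using Walker's theorem [W], proved the conjecture under several formality hypotheses. They also proved it in the following cases:

- $n\le7$;
- $X$ is simply connected and $n\le8$;
- $X$ is a simply connected Poincaré duality space and $n\le2k+4$, where $k\ge3$ is the least odd degree with $\pi_k(X)\otimes\mathbb Q\ne0$.

The last case extends a theorem of Hilali [H]. In the same three settings, [AZ] covers cohomogeneity $n-r$ at most $3$, $4$ and $2k$, respectively.

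VandeBogert [V] recently proved the analogous conjecture for $(\mathbb Z/2)^r$, through a rank theorem for free complexes in characteristic two. That rank theorem is false in characteristic zero [IW].

### New results

Let $T_r$ be the Chebyshev polynomial, defined by $T_r(\cos\psi)=\cos r\psi$.

**Theorem A.** *Every admissible action satisfies*
$$\beta\ \ge\ \gamma_r:=\frac{T_r(1+2/r)-1}{r}=(1+o(1))\,\frac{e^{2\sqrt r}}{2r}.$$

For $r=11$ this gives $\beta\ge 32$, where Amann's bound gives $28$. For $r=100$ it gives $\beta>2\cdot10^6$, where Amann's bound gives $266$.

**Theorem B.** *An admissible action satisfies $\beta\ge2^r$ in each of the following cases:*

1. *$r\le4$;*
2. *$n-r\le7$;*
3. *$n\le14$;*
4. *for some odd $k\ge3$, we have $n\le4k+2$ and $H^j(X)=0$ for all odd $j<k$.*

A simply connected space with no odd rational homotopy below degree $k$ has no odd cohomology below degree $k$. So Theorem B extends all three dimension ranges of [AZ, Theorem A], and it removes the hypotheses of simple connectivity and Poincaré duality.

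**Theorem C.** *Every admissible action satisfies $\beta\ge\exp\bigl(r^2/(n+r+1)\bigr)$.*

This bound is exponential in $r$ whenever $n=O(r)$.

The proof of Theorem A also applies to arbitrary free complexes, for which linear bounds were given in [ABI].

**Corollary D.** *Let $S=\Bbbk[t_1,\dots,t_r]_{(t_1,\dots,t_r)}$, where $\Bbbk$ is any field. A $\mathbb Z/2$-graded complex of finite free $S$-modules with nonzero homology of finite length has total rank at least $\sqrt{\gamma_r}$.*

The full conjecture is not proved here.

### Sources of the methods

We pair free complexes with the supernatural bundles of Eisenbud and Schreyer [ES], as in [EE] and, for differential modules, [B]. Boij–Söderberg theory was applied to rank conjectures in [E] and [Z]. Combining these bundles with Frobenius follows an idea used in [IMW]. Lemma 4 is an argument of Briançon–Skoda type (compare [LT]), and Lemma 5 is a characteristic $p$ form of the uniform approximation in [ELS]. Products on the Hirsch–Brown model were studied in this context by Puppe [P].

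All the statements are immediate for $r=1$, so we assume $r\ge2$ and put $m=r-1$.

## 2. Preliminaries

### The model

Let $R=H^*(B\mathbb T)=\mathbb Q[t_1,\dots,t_r]$, with $|t_i|=2$, and let $\mathfrak m=(t_1,\dots,t_r)$.

**Lemma 1.** *The graded free module $F=R\otimes H^*(X)$ has an $R$-linear differential $\partial$ of degree one with $\partial F\subset\mathfrak mF$ and $H(F)\cong H^*_{\mathbb T}(X)$. It also has an $R$-bilinear graded-commutative product, not necessarily associative, which satisfies the Leibniz rule and has unit $u=1\otimes1$.*

*Proof.* Let $A$ be a relative Sullivan model of the Borel fibration. The minimal Hirsch–Brown model provides $\partial$ and an $R$-linear homotopy equivalence $\phi:F\to A$ with $\phi(u)=1$; see [AP, Appendix B] or [Z, §3.1].

Let $\psi$ be a homotopy inverse. By minimality, $\psi\phi\equiv\mathrm{id}\pmod{\mathfrak m}$, so $\psi\phi$ is invertible. Replacing $\psi$ by $(\psi\phi)^{-1}\psi$, we may assume $\psi\phi=\mathrm{id}$. Define $xy=\psi(\phi(x)\phi(y))$. ∎

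For an admissible action, $F$ is exact over the fraction field of $R$. Its even and odd parts therefore both have rank $\beta/2$. In particular, $\beta$ is even.

### The test bundles

Over any field, let $\varpi:(\mathbb P^1)^m\to\mathbb P^m$ be multiplication of binary linear forms. This map is finite and flat, and $\varpi^*\mathcal O(1)=\mathcal O(1,\dots,1)$. Following [ES], for $b\in\mathbb Z^m$ define the vector bundle
$$\mathcal G_b=\varpi_*\mathcal O(b_1-1,\dots,b_m-1).$$
Then $\mathcal G_b(-j)=\mathcal G_{(b_1-j,\dots,b_m-j)}$, and the Künneth formula gives
$$
h^i(\mathcal G_b(-j))=\begin{cases}\prod_{l}|b_l-j|&\text{if } i=\#\{l:b_l<j\},\\0&\text{otherwise.}\end{cases}\tag{1}
$$

## 3. The superpolynomial bound

Let $S=\Bbbk[t_1,\dots,t_r]_{(t_1,\dots,t_r)}$, with maximal ideal $\mathfrak m$ and fraction field $K$. A *unital complex* is a $\mathbb Z/2$-graded complex $(F=F_0\oplus F_1,\partial)$ of finite free $S$-modules, with a graded $S$-bilinear product that satisfies the Leibniz rule and has a two-sided unit $u\in F_0$. Neither associativity nor commutativity is required.

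**Theorem 2.** *A unital complex with nonzero homology of finite length has rank at least $\gamma_r$.*

Theorem A follows by localizing the complex of Lemma 1. The asymptotic formula for $\gamma_r$ follows from $T_r(1+2/r)=\cosh(2r\operatorname{arcsinh}r^{-1/2})$.

To deduce Corollary D, let $M$ be the given complex and take $F=\operatorname{End}_S(M)$. At a nonmaximal prime, $M$ is exact. Its cycles there are infinite syzygies over a regular local ring, hence free, so $M$ is contractible there. Thus $H(F)$ has finite length. It is nonzero because $\mathrm{id}_M$ is not null-homotopic. Finally, $\operatorname{rank}F=(\operatorname{rank}M)^2$.

Here is the plan for Theorem 2. On a blow-up, the annihilator of $u$ is a line bundle $\mathcal O(-D)$. A section of a vector bundle, multiplied by $u$, gives a nonzero hypercohomology class unless the section vanishes along $D$. All these classes die once poles along $rD$ are allowed. We choose a bundle with many sections and little cohomology in this range of pole orders. The classes can then die only if $F$ has large rank.

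In this section $\beta$ denotes the rank of $F$. As before, $F_0$ and $F_1$ both have rank $\beta/2$.

### 3.1. Reduction to characteristic $p$

For $x\in F_1$, left multiplication by $x$ is a null-homotopy for left multiplication by $\partial x$. The hypothesis on $H(F)$ is therefore equivalent to the following two conditions.

- (a) For each $i$, some power of $t_i$ times $u$ is a boundary.
- (b) Some linear form on $F_0/\mathfrak mF_0$ vanishes on boundaries and takes the value $1$ on $u$.

Indeed, if (b) fails, then some null-homotopic endomorphism of $F$ is congruent to the identity modulo $\mathfrak m$. It is invertible, so $H(F)=0$.

The differential, the product, the unit and witnesses for (a) and (b) involve finitely many elements of $S$, subject to finitely many equations. Write these elements as fractions whose denominators have constant term $1$. Their coefficients generate a finitely generated subring of $\Bbbk$, which maps to $\overline{\mathbb F}_p$ for some prime $p$. Specializing, we may assume $\Bbbk=\overline{\mathbb F}_p$.

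From now on $q$ denotes a power of $p$. Let $F^{[q]}$ be the base change of $F$ along the $q$-th power map, so that all structure constants are raised to the $q$-th power. It is again a unital complex of rank $\beta$. We still write $\partial$ and $u$ for its differential and unit.

### 3.2. The divisor of the unit

Let $s$ be the rank of $\partial:F_1\to F_0$, and let $\mathfrak b$ be the ideal of $s\times s$ minors of its matrix. Let $\mathfrak c\supset\mathfrak b$ be the ideal of $s\times s$ minors after the column $u$ is appended. By (a), each $F[1/t_i]$ is contractible, so $\mathfrak b$ contains a power of $\mathfrak m$.

Let $Y_0$ be the normalized blow-up of $\operatorname{Spec}S$ along $\mathfrak m\mathfrak b\mathfrak c$. Define an effective Cartier divisor $D$ by
$$\mathfrak b\,\mathcal O_{Y_0}=\mathfrak c\,\mathcal O_{Y_0}(-D).$$
In the next two lemmas, $Y$ is any normal integral scheme that is projective and birational over $Y_0$. We also write $D$ for the pullback of $D$ to $Y$.

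**Lemma 3.** *Let $y\in Y$ and $g\in\mathcal O_{Y,y}$. Then $gu$ is a boundary in $F^{[q]}\otimes\mathcal O_{Y,y}$ if and only if $g\in\mathcal O(-qD)_y$. The support of $D$ is the closed fibre.*

*Proof.* One of the minors generates $\mathfrak b\mathcal O_{Y,y}$. By Cramer's rule, the columns $c_1,\dots,c_s$ that it uses form a basis of $\partial(F_1\otimes\mathcal O_{Y,y})$. Write $u=\sum\lambda_jc_j$ with $\lambda_j\in K$. Taking minors gives
$$\mathfrak c\,\mathcal O_{Y,y}=(1,\lambda_1,\dots,\lambda_s)\,\mathfrak b\,\mathcal O_{Y,y}.$$
Hence $(1,\lambda_1,\dots,\lambda_s)=\mathcal O(D)_y$, and so $(1,\lambda_1^q,\dots,\lambda_s^q)=\mathcal O(qD)_y$.

In $F^{[q]}$, the element $gu$ is a boundary exactly when all the $g\lambda_j^q$ lie in $\mathcal O_{Y,y}$. This proves the first assertion. The second follows from the first, with (a) and (b). ∎

The closed fibre of $Y$ has dimension $r-1$ and meets every nonempty closed subset of $Y$. So every globally generated line bundle on $Y$ is generated by $r$ sections. Applying this to a very ample bundle gives an affine open cover $U_1,\dots,U_r$.

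For a coherent sheaf $\mathcal N$ on $Y$, let $\mathbb H(\mathcal N)$ be the homology of the $\mathbb Z/2$-graded complex $\check C(\mathcal N)\otimes_SF^{[q]}$. Here $\check C$ is the ordered Čech complex of this cover. Short exact sequences of sheaves give long exact sequences for $\mathbb H$. If $\mathcal N$ is supported on the closed fibre, filtering $\check C(\mathcal N)$ by its canonical truncations gives
$$\dim\mathbb H^{\rm odd}(\mathcal N)\le\frac\beta2\sum_ih^i(\mathcal N).\tag{2}$$

**Lemma 4.** *Let $\mathcal V$ be a vector bundle on $Y$ and let $\sigma\in H^0(\mathcal V)$. Then the class of $\sigma u$ vanishes in $\mathbb H^{\rm even}(\mathcal V(rqD))$.*

*Proof.* By Lemma 3 and affineness, there are $x_i\in F_1^{[q]}\otimes\Gamma(U_i,\mathcal O(qD))$ with $\partial x_i=u$. For $i_1<\dots<i_l$, define recursively
$$w_\varnothing=u,\qquad w_{i_1\dots i_l}=x_{i_1}\cdot w_{i_2\dots i_l}.$$
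These elements have poles bounded by $lqD\le rqD$. The Leibniz rule gives
$$\partial w_{i_1\dots i_l}=\sum_j(-1)^{j-1}w_{i_1\dots\widehat{i_j}\dots i_l}.$$

Let $w^l$ be the Čech $(l-1)$-cochain with components $w_{i_1\dots i_l}$. Then $\partial w^1=u$, and $\partial w^l=\check\delta w^{l-1}$ for $l\ge2$. Also $\check\delta w^r=0$, because the cover has only $r$ members. So $u$ is the total differential of $\sum_{l=1}^r\pm w^l$, for suitable signs. Now multiply by $\sigma$. ∎

### 3.3. Replacing $D$ by the divisor of an ideal

The bundle $\mathcal O(-D)$ need not be globally generated, so we approximate it. For $l\ge1$ put
$$\mathfrak a_l=H^0(Y_0,\mathcal O(-lD)).$$
This is an $\mathfrak m$-primary ideal of $S$. It consists of the $g\in S$ with $v(g)\ge l\,v(D)$ for each of the finitely many valuations $v$ given by the components of $D$.

**Lemma 5.** *There is an integer $c\ge1$ such that $\mathfrak a_{q(\nu+c)}\subset\mathfrak a_\nu^{\,q}$ for all $\nu\ge1$ and all $q$.*

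*Proof.* Each $g\in K$ has a unique expansion $g=\sum_\alpha\phi_\alpha(g)^pt^\alpha$ with $0\le\alpha_i<p$. The maps $\phi_\alpha$ are additive, preserve $S$, and satisfy $\phi_\alpha(h^pg)=h\phi_\alpha(g)$.

Each valuation ring $\mathcal O_v$ is essentially of finite type over a perfect field, hence finite over $\mathcal O_v^p$. So $v\circ\phi_\alpha$ is bounded below on $\mathcal O_v$. Consequently there is an integer $C\geq1$ with
$$v(\phi_\alpha(g))\ge v(g)/p-C$$
for all $g\in K$, all $\alpha$ and all our valuations $v$.

Iterating, each $g\in S$ can be written as $\sum_{0\le\alpha_i<q}g_\alpha^qt^\alpha$, with $g_\alpha\in S$ and $v(g_\alpha)\ge v(g)/q-2C$. Take $c=2C$. If $g\in\mathfrak a_{q(\nu+c)}$, then every $g_\alpha$ lies in $\mathfrak a_\nu$. ∎

Fix $\nu>cr$. Let $Y$ be the normalized blow-up along $\mathfrak m\mathfrak b\mathfrak c\,\mathfrak a_\nu$, and write $\mathfrak a_\nu\mathcal O_Y=\mathcal O(-E)$. Then
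$$\nu D\le E,\qquad H^0\bigl(Y,\mathcal O(-j(\nu+c)D)\bigr)\subset H^0\bigl(Y,\mathcal O(-jE)\bigr)\quad(j\ge1).\tag{3}$$
The first statement holds by definition. For the second, let $g\in\mathfrak a_{j(\nu+c)}$ be nonzero. By Lemma 5, $g^{\lceil q/j\rceil}\in\mathfrak a_\nu^q$. Hence $\lceil q/j\rceil\operatorname{div}(g)\ge qE$, and we let $q\to\infty$.

Choose $r$ sections generating $\mathcal O(-E)$. They define a morphism
$$f:Y\to\mathbb P^m_\Bbbk,\qquad f^*\mathcal O(1)=\mathcal O(-E).$$
Its restriction to the $m$-dimensional projective scheme $E$ is surjective. Otherwise $r-1$ sections would generate $\mathcal O(-E)$. As elements of $S$ they would generate an $\mathfrak m$-primary ideal, contrary to Krull's height theorem. Therefore the generic rank $e$ of $f_*\mathcal O_E$ is positive.

### 3.4. Estimates for the test bundles

Put $|b|=1+\max_l|b_l|$. The constants below may depend on $Y$ and $f$, but not on $b$.

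**Lemma 6.**

1. $h^i(E,f^*\mathcal G_b)=e\,h^i(\mathcal G_b)+O(|b|^{m-1})$.
2. *If all the $b_l$ are sufficiently large, then $h^1(Y,f^*\mathcal G_b)=O(|b|^m)$.*
3. *There is a constant $C_0\geq0$ such that, whenever $B\ge C_0+\max_lb_l$, the bundle $\mathcal G_b$ is a subbundle of a direct sum of copies of $\mathcal O(B)$.*

*Proof.* If a coherent sheaf $\mathcal N$ on $\mathbb P^m_\Bbbk$ has support of dimension at most $a$, then
$$h^i(\mathcal N\otimes\mathcal G_b)=O(|b|^a).\tag{4}$$
By the projection formula, it suffices to prove the corresponding bound for twists of a coherent sheaf on $(\mathbb P^1)^m$. This follows by induction on $a$, the case $a=0$ being clear. Indeed, restriction to a general fibre of the $l$-th projection shows that changing $b_l$ by one changes each $h^i$ by $O(|b|^{a-1})$.

*Part 1.* The sheaves $R^jf_*\mathcal O_E$ are torsion for $j>0$. For large $a$ there are injections $\mathcal O(-a)^e\to f_*\mathcal O_E$ and $\mathcal O(-a)^e\to\mathcal O^e$ with torsion cokernels. Apply the Leray spectral sequence and (4).

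*Part 2.* Let $\tilde f:Y\to\mathbb P^m_S$ be the induced map. It is a closed immersion away from the closed fibre. Hence $R^1\tilde f_*\mathcal O_Y$ has a finite filtration whose quotients are coherent on $\mathbb P^m_\Bbbk$. By (4), it contributes $O(|b|^m)$ to $h^1(Y,f^*\mathcal G_b)$.

The other Leray term is $H^1(\tilde f_*\mathcal O_Y\otimes\mathcal G_b)$, and it vanishes when all the $b_l$ are large. To see this, resolve $\varpi^*\tilde f_*\mathcal O_Y$ on $(\mathbb P^1_S)^m$ by finite sums of line bundles. After twisting, the first $m+1$ terms have no higher cohomology, and $(\mathbb P^1_S)^m$ has cohomological dimension $m$.

*Part 3.* Embed $\varpi_*\mathcal O$ as a subbundle of a sum of copies of some $\mathcal O(C_0)$. Embed $\mathcal O(b_1-1,\dots,b_m-1)$ as a subbundle of a sum of copies of $\varpi^*\mathcal O(B-C_0)$. Push the second embedding forward and compose with the first. ∎

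### 3.5. Proof of Theorem 2

Let $\rho_1,\dots,\rho_m\in(0,r)$ and put $P(x)=\prod_l(\rho_l-x)$. For large $q$, set
$$Q=\frac q\nu,\qquad b_l=\lceil\rho_lQ\rceil,\qquad J_+=\lceil rQ\rceil,\qquad B=J_++C_0,\qquad J_-=\Bigl\lfloor\frac{q-cB}{\nu+c}\Bigr\rfloor.$$
Then $J_-=\theta Q+O(1)$, where $\theta=(\nu-cr)/(\nu+c)>0$. Consider the increasing sequence of bundles
$$\mathcal V_j=(f^*\mathcal G_b)(jE)\cong f^*(\mathcal G_b(-j)),\qquad \mathcal V_j/\mathcal V_{j-1}=\mathcal V_j|_E.$$
We estimate the rank of the $\Bbbk$-linear map
$$\Phi:H^0(\mathcal V_0)\to\mathbb H^{\rm even}(\mathcal V_0),\qquad\sigma\mapsto[\sigma u].$$

**Lower bound.** Suppose $\Phi(\sigma)=0$. Then $\sigma u$ is locally a boundary, so Lemma 3 gives $\sigma\in H^0(\mathcal V_0(-qD))$.

By Lemma 6(3), $\mathcal V_0$ is a subbundle of a sum of copies of $\mathcal O(-BE)$. Since $(B+J_-)(\nu+c)\le\nu B+q$, (3) shows that the components of $\sigma$ lie in
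$$H^0(\mathcal O(-BE-qD))\subset H^0(\mathcal O(-(\nu B+q)D))\subset H^0(\mathcal O(-(B+J_-)E)).$$
The embedding is locally split, so $\sigma\in H^0(\mathcal V_{-J_-})$.

The function $h^0-h^1$ is superadditive in short exact sequences. Therefore
$$
\begin{aligned}
\operatorname{rank}\Phi&\ge\dim H^0(\mathcal V_0)/H^0(\mathcal V_{-J_-})\\
&\ge h^0(\mathcal V_0/\mathcal V_{-J_-})-h^1(Y,\mathcal V_{-J_-})\\
&\ge\sum_{-J_-<j\le0}(h^0-h^1)(\mathcal V_j|_E)-h^1(Y,\mathcal V_{-J_-}).
\end{aligned}
$$
By (1) and Lemma 6, this gives
$$\operatorname{rank}\Phi\ge e\,Q^r\int_{-\theta}^0P(x)\,dx-O(q^{r-1}).$$

**Upper bound.** We have $rqD\le J_+E$. By Lemma 4, the image of $\Phi$ maps to zero in $\mathbb H^{\rm even}(\mathcal V_{J_+})$. The long exact sequences and (2) give
$$\operatorname{rank}\Phi\le\dim\mathbb H^{\rm odd}(\mathcal V_{J_+}/\mathcal V_0)\le\frac\beta2\sum_{0<j\le J_+}\sum_ih^i(\mathcal V_j|_E).$$
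By (1) and Lemma 6(1), the right side equals
$$\frac\beta2\,e\,Q^r\int_0^r|P(x)|\,dx+O(q^{r-1}).$$

**Conclusion.** Divide both bounds by $eQ^r$ and let $q\to\infty$. Then let $\nu\to\infty$, so that $\theta\to1$. We obtain
$$\int_{-1}^0P(x)\,dx\le\frac\beta2\int_0^r|P(x)|\,dx.$$

Take for $P$ a positive multiple of $T_r'(1-2x/r)$, which has $m$ roots in $(0,r)$. The total variation of $T_r$ on $[-1,1]$ is $2r$. The substitution $y=1-2x/r$ therefore gives
$$T_r(1+2/r)-1\le\frac\beta2\cdot2r.$$
This proves Theorem 2. ∎

## 4. Tori of rank four

Return to the graded complex $F$ of Lemma 1, over $\mathbb Q$. Fix a homogeneous basis of $H^*(X)$ containing $u$. By minimality, for each basis element $x$, the differential $\partial x$ involves only basis elements of degree less than $|x|$.

Let $\mathcal C^i$ be the sheaf on $\mathbb P^m$ associated with the graded module $\bigoplus_jF^{i+2j}$. Thus
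$$\mathcal C^i=\bigoplus_{|x|\equiv i\ (\mathrm{mod}\ 2)}\mathcal O\Bigl(\frac{i-|x|}2\Bigr),\qquad\mathcal C^{i+2}=\mathcal C^i(1).\tag{5}$$
The complex $\mathcal C$ is locally contractible, because $u$ is locally a boundary. Its cycle sheaves $\mathcal Z^i$ are therefore vector bundles, and there are exact sequences
$$0\to\mathcal Z^{i-1}\to\mathcal C^{i-1}\to\mathcal Z^i\to0.\tag{6}$$
In particular,
$$\operatorname{rank}\mathcal Z^{-1}+\operatorname{rank}\mathcal Z^{-2}=\beta/2.$$

**Proof of Theorem B(1).** The case $r\le3$ is [AP, Theorem 4.4.3]. Let $r=4$, so that we work on $\mathbb P^3$.

*Step 1: two nonzero classes.* Let $\delta:H^p(\mathcal Z^i)\to H^{p+1}(\mathcal Z^{i-1})$ be the connecting map of (6). It is injective for $p=1,2$, because line bundles on $\mathbb P^3$ have no $H^1$ or $H^2$. Also $H^0(\mathcal C^{-1})=0$. Hence
$$\kappa_1=\delta u\in H^1(\mathcal Z^{-1}),\qquad\kappa_2=\delta^2u\in H^2(\mathcal Z^{-2})$$
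are nonzero.

By the Leibniz rule, multiplication maps the tensor product of (6) with $\mathcal Z^j$ to the sequence (6) with index $i+j$. The cup product therefore satisfies $\delta(\alpha'\alpha)=\delta(\alpha')\alpha$. It follows that
$$\kappa_1\alpha=\delta\alpha,\qquad\kappa_2\alpha=\delta^2\alpha\tag{7}$$
for every $\alpha\in H^p(\mathcal Z^j)$. In particular, $\kappa_1\kappa_1=\kappa_2$. Associativity is not used here.

*Step 2: two line bundles split off.* The coordinate functional $u^*$ splits $u:\mathcal O\to\mathcal Z^0$.

Let $z$ be a basis element of top degree $n$. Its coordinate functional $z^*:\mathcal C^n\to\mathcal O$ vanishes on $\partial\mathcal C^{n-1}=\mathcal Z^n$. It thus induces a map $\mathcal Z^{n+1}\to\mathcal O$, which splits $\partial z:\mathcal O\to\mathcal Z^{n+1}$.

If $n$ is even, these two summands lie in cycle bundles of opposite parity. If $n$ is odd, they give summands $\mathcal O$ and $\mathcal O(-\frac{n+1}2)$ of $\mathcal Z^0$. There is no nonzero map from the first to the second. So the matrix of composites of the two inclusions and the two retractions is unitriangular, and their direct sum splits off.

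In either case, twisting gives decompositions
$$\mathcal Z^{-i}=\mathcal P_i\oplus\mathcal E_i\qquad(i=1,2),$$
where the $\mathcal P_i$ are sums of line bundles and $\operatorname{rank}\mathcal P_1+\operatorname{rank}\mathcal P_2=2$. Necessarily $\kappa_i\in H^i(\mathcal E_i)$.

*Step 3: $\operatorname{rank}\mathcal E_1\ge3$.* By graded commutativity, the product $\mathcal E_1\otimes\mathcal E_1\to\mathcal Z^{-2}$ factors through $\Lambda^2\mathcal E_1$. Since $\kappa_1\kappa_1\ne0$, we have $H^2(\Lambda^2\mathcal E_1)\ne0$. So $\Lambda^2\mathcal E_1$ is neither zero nor a line bundle.

*Step 4: $\operatorname{rank}\mathcal E_2\ge3$.* Put $\mathcal E=\mathcal E_2$. Since $H^2(\mathcal E)\ne0$, this bundle is not a sum of line bundles, and its rank is at least two. Suppose that the rank is exactly two.

Let $L=\Lambda^2\mathcal E$ and choose $a$ with $L(a)\cong\omega_{\mathbb P^3}$. By Serre duality, the pairing
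$$\wedge:H^2(\mathcal E)\times H^1(\mathcal E(a))\to H^3(L(a))\cong\mathbb Q\tag{8}$$
is perfect. By (7), the map
$$H^1(\mathcal E(a))\to H^3(\mathcal Z^{-4}(a)),\qquad\alpha\mapsto\kappa_2\alpha,$$
is injective. So the functional $\alpha\mapsto\kappa_2\wedge\alpha$ extends along this map to $H^3(\mathcal Z^{-4}(a))$. By Serre duality again, the extension is induced by a homomorphism $\tau:\mathcal Z^{-4}\to L$. Thus
$$\tau(\kappa_2\alpha)=\kappa_2\wedge\alpha\qquad\text{for all }\alpha\in H^1(\mathcal E(a)).$$

Define $\varphi\in\operatorname{End}(\mathcal E)$ by $\varphi(x)\wedge y=\tau(xy)$ for local sections $x,y$. Since (8) is perfect, $\varphi(\kappa_2)=\kappa_2$.

The product on $\mathcal E$ is symmetric, so $\varphi(x)\wedge y+x\wedge\varphi(y)=0$. This says that $\operatorname{tr}\varphi=0$. By Cayley–Hamilton, $\varphi^2$ is multiplication by the constant $-\det\varphi$. This constant is $1$, because $\varphi$ fixes $\kappa_2\neq0$.

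So $\varphi$ is an involution of trace zero. Its eigenspaces split $\mathcal E$ into two line bundles, which is a contradiction.

Steps 2–4 give $\beta/2\ge2+3+3=8$. ∎

## 5. Bounds involving the dimension

Let $r\geq 2$ be arbitrary again. For an integer $d\ge1$, consider the condition
$$u^*(\partial x)=0\quad\text{for every basis element }x\text{ with }|x|<2d-1.\tag{$*_d$}$$
It always holds for $d=1$. It holds for $d=2$ if $H^2(B\mathbb T)\to H^2_{\mathbb T}(X)$ is injective. By parity, it holds for $d=(k+1)/2$ if $k$ is odd and $X$ has no odd cohomology below degree $k$.

**Proposition 7.** *Assume $(*_d)$. Put $N=\lfloor(n+r)/2\rfloor$ and $I=\{d,d+1,\dots,N\}$. Then $|I|\ge r$, and every real polynomial $P$ of degree less than $r$ satisfies*
$$|P(0)|\le(\beta-1)\max_{j\in I}|P(j)|.\tag{9}$$

*Proof.* Let $\mathcal C'\subset\mathcal C$ be the subcomplex spanned by the basis elements of degree less than $2d-1$. By $(*_d)$, the map $u^*$ is a chain retraction of $u:\mathcal O\to\mathcal C'$. Since $\mathcal C$ is exact, every vector bundle $\mathcal G$ gives an injection into ordinary hypercohomology:
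$$H^0(\mathcal G)\hookrightarrow\mathbb H^0(\mathcal C'\otimes\mathcal G)\cong\mathbb H^{-1}((\mathcal C/\mathcal C')\otimes\mathcal G).$$
The same holds after pulling the complexes back by $t_i\mapsto t_i^M$, which multiplies all the twists in (5) by $M$. The hypercohomology spectral sequence then gives
$$h^0(\mathcal G)\le\sum_{|x|\ge2d-1}\ \sum_{\substack{0\le p\le m\\ |x|+p\text{ odd}}}h^p\bigl(\mathcal G(-Mj_{x,p})\bigr),\qquad j_{x,p}=\frac{|x|+p+1}2\in I.\tag{10}$$

Let $0<\rho_1<\dots<\rho_m$ be rational numbers with common denominator $M$. Take $\mathcal G=\mathcal G_{(M\rho_1,\dots,M\rho_m)}$, and put $P_\rho(y)=\prod_l(\rho_l-y)$. By (1), the left side of (10) is $M^mP_\rho(0)$. The term indexed by $(x,p)$ is $M^m|P_\rho(j_{x,p})|$ if exactly $p$ roots are less than $j_{x,p}$, and it is zero otherwise.

If $|I|\le m$, we could include all of $I$ among the roots and make the right side zero. Hence $|I|\ge r$.

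Now suppose that an integer lies strictly between any two consecutive roots. Then each $x$ contributes at most one nonzero term to (10). Indeed, suppose that $p$ and $p+2a$ both contribute, with $a\geq1$. The open interval $(j_{x,p},\,j_{x,p}+a)$ then contains $2a$ roots, hence at least $2a-1$ integers. But it contains only $a-1$ integers.

At most $\beta-1$ basis elements occur in (10). So (9) holds for $P_\rho$ whenever the roots are separated in this way. By continuity, this remains true for irrational roots.

Finally, among real polynomials of degree at most $m$ with $P(0)=1$, choose one that minimizes $\max_I|P|$. By Chebyshev's alternation theorem, applied to the Haar system $y,\dots,y^m$ on $I$, it alternates in sign at $m+1$ points of $I$. It therefore has $m$ positive roots separated by integers. So it satisfies (9), and by minimality so does every $P$. ∎

We record two consequences. First, if $N\le \lambda d$ with $\lambda>1$, rescaling $T_{r-1}$ to the interval $[d,\lambda d]$ gives
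$$\beta\ge1+T_{r-1}\Bigl(\frac{\lambda+1}{\lambda-1}\Bigr).\tag{11}$$

Second, by (9) and Hahn–Banach, there are real numbers $a_j$ for $j\in I$, with $\sum|a_j|\le\beta-1$, such that $P(0)+\sum a_jP(j)=0$ whenever $\deg P<r$. Equivalently,
$$g(z)=1+\sum_{j=d}^Na_jz^j\ \text{ is divisible by }(1-z)^r,\qquad 1+\sum_{j=d}^N|a_j|\le\beta.\tag{12}$$

### Proof of Theorem C

Take $d=1$ and put $a_0=1$. Let $\pi_0,\dots,\pi_N$ be the orthonormal polynomials for counting measure on $\{0,\dots,N\}$. The formulas for the discrete Chebyshev polynomials [S, §2.8] give
$$\pi_l(0)^2=\frac{(2l+1)\,(N!)^2}{(N+l+1)!\,(N-l)!}=w_l-w_{l+1},\qquad w_l=\frac{(N!)^2}{(N+l)!\,(N-l)!},$$
where $w_{N+1}=0$.

The vector $(a_0,\dots,a_N)$ is orthogonal to $\pi_0,\dots,\pi_{r-1}$. By Cauchy–Schwarz,
$$1=a_0^2\le\Bigl(\sum_ja_j^2\Bigr)\sum_{l=r}^N\pi_l(0)^2\le\beta^2w_r.$$
Using $\log(x/y)\ge2(x-y)/(x+y)$ for $x\ge y>0$, we obtain
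$$2\log\beta\ge\sum_{i=1}^r\log\frac{N+i}{N+1-i}\ge\sum_{i=1}^r\frac{2(2i-1)}{2N+1}\ge\frac{2r^2}{n+r+1}.\qquad∎$$

### A reduction for Theorem B(2) and B(3)

Suppose that some nonzero $t\in H^2(B\mathbb T)$ vanishes in $H^2_{\mathbb T}(X)$. Choose a circle $C\subset\mathbb T$ such that $t$ restricts nontrivially to $BC$. Then $X'=(X\times E\mathbb T)/C$ is a $\mathbb T/C$-space with the same equivariant cohomology as $X$.

The circle bundle $X\times E\mathbb T\to X'$ has zero rational Euler class. So the Gysin sequence gives
$$H^j(X)\cong H^j(X')\oplus H^{j-1}(X').$$
Thus the action on $X'$ is admissible, with invariants $(r-1,\,n-1,\,\beta/2)$.

By induction on $r$ and Theorem B(1), we may therefore assume $(*_2)$ and $r\ge5$ when proving B(2) and B(3).

### Proof of Theorem B(2)

Here $N\le r+3$. The polynomial in (12) is therefore $g=(1-z)^rh$, where
$$h(z)=1+rz+az^2+bz^3$$
for some real $a,b$. For $0\le\psi<\pi/2$, put
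$$G(\psi)=\operatorname{Re}\bigl(e^{-5i\psi}h(-e^{2i\psi})\bigr)=\cos5\psi-r\cos3\psi+(a-b)\cos\psi.$$
Since $|g|\le\beta$ on the unit circle, $|G(\psi)|\le\beta(2\cos\psi)^{-r}$. Writing $s=\sin^2\psi$, we get
$$4s(r-3+4s)=\frac{G(\psi)}{\cos\psi}-G(0)\le\frac\beta{2^r}\Bigl(1+(1-s)^{-(r+1)/2}\Bigr).$$

Choose $s=2/(r+1)\le1/3$. The left side is $8-16s(1-s)\ge40/9$. The bracket on the right is $1+(1-s)^{-1/s}\le35/8$. Since $40/9>35/8$, we conclude that $\beta\ge2^r$. ∎

### Proof of Theorem B(3) and B(4)

Take $d=2$ in case (3), and $d=(k+1)/2$ in case (4). In both cases we may assume $(*_d)$, with $d\ge2$, $n\le8d-2$ and $r\ge5$. Thus
$$N\le4d-1+\lfloor r/2\rfloor.$$
We apply (11).

- If $r=5$, then $N\le9d/2$. Hence $\beta\ge1+T_4(11/7)>31$.
- If $r=6$, then $N\le5d$. Hence $\beta\ge1+T_5(3/2)=62.5$. Since $\beta$ is even, $\beta\ge64$.

If $r\ge7$ and $d=2$, then $n-r\le7$, and B(2) applies. So assume $d\ge3$. We use the inequality $T_j(x)\ge\frac12\bigl(x+\sqrt{x^2-1}\bigr)^j$ for $x\ge1$.

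- If $7\le r\le9$, then $N\le5d$. The values of $T_{r-1}(3/2)$ are $161$, $421.5$ and $1103.5$, and each exceeds $2^r$.
- If $10\le r\le15$, then $N\le6d$. Hence $\beta>T_{r-1}(7/5)\ge2^r(1.18)^{r-1}/4>2^r$.
- If $r\ge16$, then the inequality $N\ge d+r-1$ from Proposition 7 forces $r\le6d$, so $N\le7d$. Hence $\beta>T_{r-1}(4/3)\ge2^r(1.1)^{r-1}/4>2^r$.

This completes the proof of Theorem B. ∎
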